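# Givental–Teleman reconstruction and Virasoro constraints in real Gromov–Witten theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a relation on the moduli spaces of real curves of every positive genus. It extends the genus 0 relation behind the real WDVV equation of Georgieva and Zinger. We use it to classify the real extensions of a semisimple cohomological field theory. For real-oriented manifolds with semisimple quantum cohomology, such as $\mathbb P^{2m-1}$, this expresses the real Gromov–Witten invariants of all genera through genus 0 data and proves real Virasoro constraints. It also gives a closed formula for the signed counts of real elliptic curves in $\mathbb P^3$.

## 1. Introduction

By the work of Givental [Gi] and Teleman [T], semisimple quantum cohomology determines the Gromov–Witten (GW) invariants of all genera, and these satisfy the Virasoro constraints. Georgieva and Zinger constructed real GW invariants in all genera [GZ2]. In [GZ6, §1] they pose the problem of establishing real analogues of the results of Givental and Teleman. They note that a real analogue of the Virasoro conjecture is unknown even for target curves.

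**Previous results.** To my knowledge, the best results so far are the following.

* In genus 0, the real WDVV relation [GZ1] computes the real invariants of $\mathbb P^{2m-1}$. A reconstruction theorem and a topological recursion relation, both in genus 0, are proved in [GZ6], the former using [CGZ].
* In positive genus, torus localization computes the invariants of $\mathbb P^{2m-1}$ one genus and degree at a time [GZ4]. Niu and Zinger [NZ] tabulate those of $\mathbb P^3$ up to degree 8.
* The real theory of local curves is solved in [GI]. As reported in [GZ6], Guidoni found CKP and KdV hierarchies for real $\mathbb P^1$.

**New results.** Let $X$ be a compact connected symplectic manifold of dimension $2n$, with $n$ odd and $H^{\rm odd}(X;\mathbb Q)=0$. Fix an anti-symplectic involution $\phi$ and a real orientation in the sense of [GZ5]. Let $*$ be the big quantum product at a generic anti-invariant class, with the Novikov variables of §2.2. Call $X$ *semisimple* if $*$ is semisimple.

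This holds whenever $\phi^*=-1$ on $H^2$ and the small quantum cohomology is generically semisimple. In particular it holds for $\mathbb P^{2m-1}$ with either standard involution.

**Theorem A (reconstruction).** *Suppose some class $a$ with $\phi^*a=-a$ is invertible for $*$. Then the real GW classes of all genera are determined by the complex GW classes and the real genus 0 classes.*

Theorem A does not require semisimplicity.

**Theorem B (classification).** *Let $\Omega$ be a semisimple cohomological field theory with flat unit on $V$, satisfying the necessary symmetry (2.1). Its real extensions are in bijection with power series $K\in W[[z]]$, where $W\subset V$ is a subspace of half the dimension. The bijection is given by formulas (5.1) and (5.2).*

For semisimple $X$, the recursion (6.6) computes $K$ from the primary genus 0 invariants. So all real invariants are given by an explicit formula in genus 0 data.

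**Theorem C (Virasoro constraints).** *If $X$ is semisimple, its real descendant potential (6.1) is annihilated by the operators $L_2,L_4,L_6,\dots$ of §6.1.*

Only the even operators act on the real phase space. They depend only on the cohomology ring, $c_1(X)$ and $\phi^*$.

Let $N_d$ be the number of complex rational degree $d$ curves in $\mathbb P^3$ through $2d$ points. Let $\tilde N_d$ be the number through $2d-1$ points and 2 lines. Let $N^{\mathbb R}_{1,d}$ be the real genus 1, degree $d$ invariant with $d$ conjugate pairs of point constraints. It is a signed count of real elliptic curves [GZ4, NZ].

**Theorem D.**
$$\sum_{k\ge1}\frac{N^{\mathbb R}_{1,2k}}{4^k(2k-1)!}\,q^k=\frac{\sum_{d\ge1}d\,(N_d-\tilde N_d)\,q^d/(2d-1)!}{32+8\sum_{d\ge1}\tilde N_d\,q^d/(2d-1)!}.$$

**Method.** The idea of [GZ1] is to find a relation among strata with a conjugate pair of nodes, along which real invariants split. Their relation is $[\Gamma_1]+[\Gamma_{\bar1}]=[\Gamma_2]+[\Gamma_{\bar2}]$ on $\mathbb R\overline M_{0,3}$. They also obtain the resulting WDVV equation by pulling back a complex relation and showing that real nodes contribute nothing.

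We show in the same way that, in genus $g\geq1$, a product of $6g-1$ classes of the form $\Gamma+\bar\Gamma$ is supported on strata that lower the genus. The complex relation used is a cohomological form of the nilpotence principle of Voevodsky and Voisin [Voe, Voi].

**Scope.** We use the standard properties of the virtual classes listed in §2.2. We do not treat real marked points or targets with odd cohomology. Among target curves, Theorem C therefore covers only $\mathbb P^1$.

## 2. Real cohomological field theories

### 2.1. Definition

Coefficients lie in an algebraically closed field $\Bbbk$ of characteristic 0. Moduli spaces are orbifolds. The cohomology of a disjoint union means the direct sum.

For $\ell\ge1$, let $\mathcal R_\ell$ be the moduli space of stable real curves $(C,\sigma)$ with $\ell$ conjugate pairs $(z_i^+,z_i^-)$ of marked points. We allow $C$ to be disconnected, provided every connected component carries a marked point. The genus is defined by $1-g=\chi(\mathcal O_C)$.

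Every such curve is a disjoint union of pieces of two kinds:

* connected real curves, with moduli $\mathbb R\overline M_{g,\ell}$, where $g+\ell\ge2$;
* *doublets* $C_0\sqcup\overline{C_0}$. Those with all $z_i^+$ on $C_0$ form a copy of $\overline M_{h,\ell}$, and have $g=2h-1$.

Let $c_i$ interchange $z_i^+$ and $z_i^-$. Let $\psi_i$ be the cotangent class at $z_i^+$, so that $c_i^*\psi_i=-\psi_i$.

Let $\iota$ glue $z_{\ell+1}^\pm$ to $z_{\ell+2}^\pm$. It is defined on those components of $\mathcal R_{\ell+2}$ for which the result lies in $\mathcal R_\ell$. Its domain parametrizes curves with a distinguished non-real node with ordered branches. The map $\iota$ is an immersion. Its normal bundle is the complex line of smoothings of that node, with Euler class $-\psi_{\ell+1}-\psi_{\ell+2}$. This defines a Gysin map $\iota_*$.

Let $V$ be a finite-dimensional vector space with a nondegenerate symmetric form $\eta$ and an involution $\phi$ such that $\eta(\phi a,\phi b)=-\eta(a,b)$. Let $\Delta\in V\otimes V$ be the inverse of $\eta$. Then $(\phi\otimes\phi)\Delta=-\Delta$.

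**Definition.** A *real CohFT* is a collection of multilinear functions $\Phi(\gamma;v_1,\dots,v_\ell)$ of $\gamma\in H^*(\mathcal R_\ell)$ and $v_i\in V$, vanishing for $\gamma$ of odd degree, such that:

* **(R1)** $\Phi$ is invariant under permutations of the pairs, and $\Phi(c_i^*\gamma;\dots,v_i,\dots)=\Phi(\gamma;\dots,-\phi v_i,\dots)$.
* **(R2)** $\Phi$ is multiplicative under disjoint union of curves.
* **(R3)** $\Phi(\iota_*\gamma;v_1,\dots,v_\ell)=\Phi(\gamma;v_1,\dots,v_\ell,\Delta)$.

An insertion $f\in V[[z]]$ in the $i$-th place means $f(\psi_i)$. By (R1), $c_i$ acts on such insertions by
$$(sf)(z)=-\phi f(-z).$$

On $\overline M_{h,\ell}\subset\mathcal R_\ell$, write $\Phi(\gamma;v)=\int\gamma\,\Omega_{h,\ell}(v)$. The classes $\Omega$ form an ordinary cohomological field theory (CohFT). We call it the *complex part* of $\Phi$, and we call $\Phi$ a *real extension* of $\Omega$.

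The map $c_1\cdots c_\ell$ acts on $\overline M_{h,\ell}$ as complex conjugation, which has orientation sign $(-1)^{h-1+\ell}$. Hence
$$\operatorname{conj}^*\Omega_{h,\ell}(v_1,\dots,v_\ell)=(-1)^{h-1}\,\Omega_{h,\ell}(\phi v_1,\dots,\phi v_\ell).\tag{2.1}$$
In particular, $\phi$ is an automorphism of the product $*$ defined by $\Omega_{0,3}$.

### 2.2. The real CohFT of $X$

Let $H=H^*(X;\mathbb C)$, with Poincaré pairing $\eta$ and dual homogeneous bases $T_\alpha,T^\alpha$. Write $\phi$ for $\phi^*$, and $H^\pm$ for its eigenspaces. Write $|v|$ for half the degree of $v$. Let $\mathcal L$ be the line bundle of the real orientation.

We orient the moduli spaces of real maps as in [GZ5, GZ6] and use the following facts. See [GZ5, Propositions 3.12–3.14] and [GZ6, Theorem 1.2], which build on [GZ3].

* **(G1)** Permuting the pairs preserves the orientation. Interchanging the two points of a pair reverses it.
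* **(G2)** On a disjoint union of domains of genera $g_1,g_2$, the orientation is $(-1)^{\frac{n-1}2(g_1-1)(g_2-1)}$ times the product orientation.
* **(G3)** On doublets with all $z_i^+$ on a component of degree $\beta$, it is $(-1)^{\langle c_1(\mathcal L),\phi_*\beta\rangle}$ times the complex orientation.
* **(G4)** The virtual class splits at a conjugate pair of nodes by insertion of the diagonal of $X$, with sign $+$ for the co-orientation above.
* **(G5)** The virtual dimension in degree $B$ is the even number $(1-g)(n-3)+c_1(B)+2\ell$. Suppose $B\ne0$ or $g+\ell\ge2$. An extra insertion $\mathbf 1\psi$ multiplies a connected $\ell$-point invariant by $2(g-1+\ell)$. An extra insertion $D\in H^2\cap H^-$ multiplies it by $D(B)$ and adds twice the usual terms in which $v_i\psi^{k_i}$ is replaced by $Dv_i\psi^{k_i-1}$.

Let $\Lambda$ be the Novikov ring of $H_2(X;\mathbb Z)/\text{torsion}$, and put $\zeta=\mathrm i^{(n-1)/2}$. We use the weights
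$$\zeta^{(g-1)^2}Q^B\ \text{ for real maps},\qquad(-1)^{\langle c_1(\mathcal L),\phi_*\beta\rangle}Q^{\beta-\phi_*\beta}\ \text{ for complex maps}.$$
The factor $\zeta^{(g-1)^2}$ cancels the sign in (G2). It equals 1 on doublets and is unchanged by $g\mapsto g-2$. So the weighted integrals of $\gamma\prod\mathrm{ev}_i^*v_i$ define a real CohFT $\Phi^0$.

For a formal point $t\in H^-$, put
$$\Phi(\gamma;v)=\sum_{m\ge0}\frac1{2^mm!}\,\Phi^0(\pi_m^*\gamma;v,t,\dots,t),$$
where $\pi_m$ forgets $m$ pairs. The smoothing parameter of a non-real node pulls back to the product of those of the nodes above it, all of which are non-real. So $\pi_m^*\iota_*=\iota_*\pi_m^*$, and $\Phi$ is again a real CohFT. Each extra pair can be placed on a doublet in two ways, which contribute equally. Hence the complex part of $\Phi$ is the usual GW CohFT shifted to $t$.

We take $\Bbbk$ to be the algebraic closure of the fraction field of $\Lambda[[t]]$, and $V=H\otimes\Bbbk$. We write $\langle\cdots\rangle_h$ and $\langle\cdots\rangle^{\mathbb R}_g$ for the weighted connected descendant invariants. Double brackets denote their shifts to $t$, with coefficients $1/m!$ and $1/(2^mm!)$ respectively.

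## 3. A relation in every genus

Let $j:\mathbb R\overline M_{g,\ell}\to\overline M_{g,2\ell}$ forget the real structure. The next lemma extends the observation of [GZ1, §6] that real nodes do not contribute.

**Lemma 1.** *Let $\xi:Y\to\overline M_{g,2\ell}$ be a one-node gluing map. Let $P\subset\mathcal R_{\ell+2}$ parametrize real curves with a distinguished non-real node of type $\xi$, and let $j_P:P\to Y$ be the natural map. Then $j^*\xi_*\alpha=\iota_*j_P^*\alpha$ for all $\alpha\in H^*(Y)$.*

*Proof.* The fibre product of $j$ and $\xi$ parametrizes real curves with a distinguished node of type $\xi$. Distinct nodes cannot merge in a family. So the fibre product is the disjoint union of $P$ and the locus $P'$ where the node is real.

Use $\sigma$-equivariant coordinates on the deformation space of the curve. Near $P$, the smoothing parameter of the node is a free complex coordinate on the real locus. So the intersection is transverse there and contributes $\iota_*j_P^*\alpha$.

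Near $P'$, the smoothing parameter is a free real coordinate on the real locus. So the intersection is clean, with excess bundle of real rank 1. The twisted Euler class of such a bundle is 2-torsion. By the excess intersection formula, $P'$ contributes zero. ∎

Fix $g,\ell\ge1$ and put $N=6g-1$. Label the points of $\overline M_{g,2\ell+2N}$ by $z_i^\pm$ for $i\le\ell$ and $y_k^\pm$ for $k\le N$. The universal curve $\overline M_{g,3}\to\overline M_{g,2}$ has two sections $z_1^\pm$. Let $D_k^\pm$ be the pullbacks of their classes under the map that retains $z_1^+,z_1^-,y_k^+$.

On $\mathbb R\overline M_{g,\ell+N}$, put $\Gamma_k=j^*D_k^+$. Let $\bar\Gamma_k$ be the pullback of $\Gamma_k$ under the interchange of $y_k^+$ and $y_k^-$.

**Proposition 2.** *We have*
$$\prod_{k=1}^N(\Gamma_k+\bar\Gamma_k)=\iota_*\vartheta,$$
*where $\vartheta$ is supported on components of $\mathcal R_{\ell+N+2}$ on which every connected component of the curve has genus less than $g$.*

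*Proof.* The real structure identifies $(C,z_1^+,z_1^-,y_k^+)$ with the conjugate of $(C,z_1^-,z_1^+,y_k^-)$. Conjugation reverses the co-orientation of a divisor. Hence $j^*D_k^-=-\bar\Gamma_k$, and the left side is the pullback of
$$\delta=\prod_{k=1}^N(D_k^+-D_k^-).$$

Let $p:\overline M_{g,2\ell+2N}\to\overline M_{g,2}$ retain $z_1^\pm$. Let $O\subset\overline M_{g,2}$ be the open set of curves with a smooth component of genus $g$. For a curve in $O$, both marked points lie on the same irreducible component. So $D_k^+-D_k^-$ restricts to zero in the cohomology of every fibre of $p$ over $O$.

Each factor of $\delta$ therefore lies in the first step $F^1$ of the Leray filtration of $H^*(p^{-1}(O))$. This filtration is multiplicative, and $F^N=0$ because $N>\dim_{\mathbb R}O=6g-2$. Thus $\delta$ vanishes on $p^{-1}(O)$.

The complement of $p^{-1}(O)$ is a union of boundary divisors. The node of each is either nonseparating or separates two parts of positive genus. By [D, Corollaire 8.2.8], a class on a smooth projective orbifold that vanishes off a union of divisors is a sum of Gysin images from their resolutions. So $\delta=\sum\xi_*\alpha_\xi$, summed over the gluing maps of these divisors.

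Normalizing such a node leaves only connected components of genus less than $g$. Lemma 1 finishes the proof. ∎

## 4. Proof of Theorem A

We prove the following statement about arbitrary real CohFTs.

**Theorem 3.** *Let $\Phi,\Phi'$ be real CohFTs with the same complex part, which agree on every $\mathbb R\overline M_{0,\ell}$. Suppose $\phi a=-a$ and multiplication by $a$ is invertible. Then $\Phi=\Phi'$.*

*Proof.* Put $\Theta=\Phi-\Phi'$. We show that $\Theta=0$ on $\mathbb R\overline M_{g,\ell}$ by induction on $g\geq1$, and for fixed $g$ by induction on $\ell$. Let $\gamma\in H^*(\mathbb R\overline M_{g,\ell})$, and let $\pi$ forget the pairs $y_k^\pm$.

By Proposition 2, (R2), (R3) and the induction on $g$,
$$\Theta\Big(\pi^*\gamma\prod_k(\Gamma_k+\bar\Gamma_k);\,v_1,\dots,v_\ell,a,\dots,a\Big)=0.$$
Since $-\phi a=a$, the $2^N$ terms of the expanded product contribute equally by (R1). Hence
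$$\Theta(\pi^*\gamma\cdot\Gamma_1\cdots\Gamma_N;\,v_1,\dots,v_\ell,a,\dots,a)=0.\tag{4.1}$$

We now evaluate the left side. The class $D_1^+\cdots D_N^+$ is pulled back from the space $\overline M_{g,2+N}$ with points $z_1^\pm,y_1^+,\dots,y_N^+$. There, $D_k^+$ is supported on curves having a rational tail that contains $z_1^+$ and $y_k^+$ but not $z_1^-$.

Since $g\ge1$, any two rational tails are nested or disjoint. So these supports intersect in the smooth divisor
$$\xi:\overline M_{g,2}\times\overline M_{0,N+2}\hookrightarrow\overline M_{g,2+N},$$
on which one tail carries $z_1^+$ and all the $y_k^+$. By the Thom isomorphism, $D_1^+\cdots D_N^+=\xi_*\alpha$ with $\deg\alpha=2N-2$.

The fibre of $\overline M_{g,2+N}\to\overline M_{g,2}$ over a smooth curve $C$ maps birationally to $C^N$. On this fibre the product is the pullback of the point class, so it has degree 1. Therefore
$$\alpha=1\otimes[\mathrm{pt}]+\sum_r\alpha_r'\otimes\alpha_r'',\qquad\deg\alpha'_r>0.$$

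The pullback of $\xi_*\alpha$ to $\overline M_{g,2\ell+2N}$ is the usual sum over distributions of the forgotten points. Apply Lemma 1 to each term.

The tail contains $z_1^+$ but not $z_1^-$, so it is disjoint from its conjugate. In particular it contains no $y_k^-$. Normalizing the pair of nodes gives a doublet and a connected real curve of genus $g$. If the tail contains some $z_i^\pm$ with $i\ge2$, that real curve has fewer than $\ell$ pairs. Such terms vanish by the induction on $\ell$.

One term remains. By (R2) and (R3), equation (4.1) becomes
$$\Theta(\gamma;\,a^{*N}*v_1,v_2,\dots,v_\ell)+\sum_r\Theta(\gamma\,\alpha_r';\,A_rv_1,v_2,\dots,v_\ell)=0.$$
Here $\alpha_r'$ is pulled back to $\mathbb R\overline M_{g,\ell}$, and $A_r$ is defined by $\eta(A_rv,w)=\int\alpha_r''\,\Omega_{0,N+2}(v,a,\dots,a,w)$.

By descending induction on $\deg\gamma$, the sum over $r$ vanishes. Multiplication by $a^{*N}$ is invertible, so $\Theta(\gamma;\cdot)=0$. ∎

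## 5. Proof of Theorem B

Let $\Omega$ be as in Theorem B. Each primitive idempotent $e$ satisfies $\eta(e,e)\ne0$ and $\eta(\phi e,\phi e)=-\eta(e,e)$. So $\phi$ permutes the primitive idempotents without fixed points.

Choose one idempotent from each pair. Let $W$ be their span and $\varepsilon$ their sum. Then $V=W\oplus\phi W$ as Frobenius algebras. The element $\varepsilon-\phi\varepsilon$ is anti-invariant and invertible, so Theorem 3 applies.

### 5.1. The complex part

We use Teleman's theorem [T] in the form given in [PPZ]. Let $\Omega^{\rm top}$ be the degree 0 part of $\Omega$. There is a unique $R\in1+z\operatorname{End}(V)[[z]]$ with $R(z)R^*(-z)=1$ such that $\Omega=R\Upsilon$, where
$$\Upsilon_{h,\ell}(v)=\sum_m\frac1{m!}\pi_{m*}\Omega^{\rm top}_{h,\ell+m}(v,T,\dots,T),\qquad T(z)=z\mathbf 1-zR^{-1}(z)\mathbf 1.$$
Here $R\Upsilon$ is the sum over stable graphs with $\Upsilon$ at the vertices, $R^{-1}(\psi)$ on the legs, and on the edges
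$$\Pi(z,w)=\frac{\Delta-(R^{-1}(z)\otimes R^{-1}(w))\Delta}{z+w}.$$

Conjugation negates each $\psi$. It also anticommutes with pushforward along one-node gluing maps and one-point forgetful maps. So $\operatorname{conj}^*$ has the effect of replacing $R(z)$ by $R(-z)$. The operation on the right of (2.1) fixes $\Omega^{\rm top}$ and replaces $R$ by $\phi R\phi$.

By uniqueness, $R(-z)=\phi R(z)\phi$. It follows that
$$Rs=sR,\qquad sT=T,\qquad(s\otimes s)\Pi=\Pi.$$
In particular $\Upsilon$ satisfies (2.1). It is also the direct sum of its restrictions to $W$ and $\phi W$.

### 5.2. Real extensions of $\Upsilon$

Let $d_k:\overline M_{h,\ell+k}\to\mathcal R_\ell$ send $C$ to $C\cup\overline C$, with each of the last $k$ points identified with its conjugate. The points $z_i^+$ lie on $C$, and the genus is $2h+k-1$.

For $K\in W[[z]]$ and $v_i\in W$, define
$$\Psi^K(\gamma;v_1,\dots,v_\ell)=\sum_{h,k\ge0}\frac1{k!}\int_{\overline M_{h,\ell+k}}d_k^*\gamma\cdot\Upsilon_{h,\ell+k}(v_1,\dots,v_\ell,K,\dots,K)\tag{5.1}$$
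on connected real curves and on doublets. Extend to insertions from $\phi W$ by (R1), and to disjoint unions by (R2).

**Lemma 4.** *$\Psi^K$ is a real extension of $\Upsilon$.*

*Proof.* Doublets receive only the term $k=0$. So the complex part equals $\Upsilon$ on $W$ and vanishes on mixed insertions. By (2.1) it also equals $\Upsilon$ on $\phi W$.

It remains to check (R3) for $v_i\in W$. Write $\Delta=\Delta_W+\Delta_{\phi W}$. The non-real nodes of $d_k(C)$ are the nodes of $C$ and those of $\overline C$, and $d_k$ is transverse to $\iota$.

By the splitting axiom for $\Upsilon$, the nodes of $C$ contribute $\Psi^K(\gamma;v,\Delta_W)$ to $\Psi^K(\iota_*\gamma;v)$. The smoothing parameter of a node of $\overline C$ is the conjugate of the corresponding parameter for $C$, so its co-orientation is reversed. These nodes contribute
$$-\Psi^K(c_{\ell+1}^*c_{\ell+2}^*\gamma;v,\Delta_W)=-\Psi^K(\gamma;v,(\phi\otimes\phi)\Delta_W)=\Psi^K(\gamma;v,\Delta_{\phi W}).\qquad∎$$

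### 5.3. The action of $R$

Let $\iota_e$ glue the last $2e$ marked pairs into $e$ conjugate pairs of nodes. Define
$$\Phi^K(\gamma;v_1,\dots,v_\ell)=\sum_{e\ge0}\frac1{4^e\,e!}\,\Psi^K\big(\iota_e^*\gamma;\,R^{-1}v_1,\dots,R^{-1}v_\ell,\Pi^{\otimes e}\big).\tag{5.2}$$
For each $\gamma$ the sum is finite.

**Lemma 5.** *$\Phi^K$ is a real extension of $\Omega$.*

*Proof.* Axiom (R1) follows from $Rs=sR$. Axiom (R2) follows by distributing the $e$ listed nodes among the pieces of a disjoint union.

For (R3) we compute $\iota_e^*\iota_*\gamma$. The fibre product of $\iota_e$ and $\iota$ parametrizes curves with $e$ listed nodes and one distinguished node $x$. There are two cases.

* The node $x$ belongs to none of the listed conjugate pairs. The intersection is transverse, and (R3) for $\Psi^K$ inserts $\Delta$ at $x$.
* The node $x$ belongs to a listed pair. There are $4e$ possibilities, given by the pair, the node in the pair, and the order of its branches. The excess class is the Euler class of the smoothings of $x$. All $4e$ terms are equal, because $\Pi$ is symmetric and $s\otimes s$-invariant. Since $4e/(4^ee!)=1/(4^{e-1}(e-1)!)$, they insert $-(z+w)\Pi$ at $x$ with the correct coefficient.

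The total insertion at $x$ is $\Delta-(z+w)\Pi=(R^{-1}\otimes R^{-1})\Delta$. This is (R3).

On a doublet, each listed node lies on $C_0$ or on $\overline{C_0}$, and the two choices contribute equally. The coefficient becomes $1/(2^ee!)$, which gives the graph sum $R\Upsilon=\Omega$. ∎

### 5.4. Genus 0

**Lemma 6.** *Let $\ell\ge2$. Suppose two real extensions of $\Omega$ agree on $\mathbb R\overline M_{0,\ell'}$ for all $\ell'<\ell$. Then their difference $\Theta$ on $\mathbb R\overline M_{0,\ell}$ vanishes on classes of positive degree. Moreover, there is a unique $\nu\in W$ with*
$$\Theta(1;v_1,\dots,v_\ell)=\eta(v_1*\cdots*v_\ell,\nu)\qquad\text{for all }v_i\in W.$$

*Proof.* By [CGZ, Theorem 2.2], the ring $H^*(\mathbb R\overline M_{0,\ell})$ is generated by two kinds of classes. The first have degree 1, and all products of two of them vanish. The second are the classes of the strata with a conjugate pair of nodes.

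So every class of positive even degree lies in the image of $\iota_*$. On each such stratum the real component has fewer than $\ell$ pairs. The first claim now follows from (R2) and (R3).

Put $\theta=\Theta(1;\cdot)$. As in [GZ1], pull back to $\mathbb R\overline M_{0,\ell+1}$ the relation
$$(z_0^+z_1^+\,|\,z_2^+z_0^-)=(z_0^+z_2^+\,|\,z_1^+z_0^-)$$
on $\overline M_{0,4}$, using Lemma 1. Evaluate $\Theta$ on it with insertions $w,v_1,\dots,v_\ell\in W$.

A non-real node of a genus 0 curve cuts off a tail disjoint from its conjugate. Tails with three or more marked points contribute zero by hypothesis. The tails $\{z_0^-,z_i^+\}$ contribute zero because $\phi w*v_i=0$. What remains is
$$\theta(w*v_1,v_2,\dots)=\theta(v_1,w*v_2,\dots).$$
Since $\theta$ is symmetric, $\theta(v_1,\dots,v_\ell)=\theta(v_1*\cdots*v_\ell,\varepsilon,\dots,\varepsilon)$. This gives $\nu$. ∎

*Proof of Theorem B.* Write $K=\sum K_mz^m$. The connected genus 0 part of $\Phi^K$ is linear in $K$, because connected genus 0 curves have $(h,k)=(0,1)$ in (5.1).

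Since $\dim_{\mathbb C}\overline M_{0,\ell+1}=\ell-2$, the coefficient $K_m$ can contribute only on a real component with at least $m+2$ pairs. In the terms of (5.2) with $e>0$, the real component has fewer than $\ell$ pairs. So on $\mathbb R\overline M_{0,\ell}$ only $K_0,\dots,K_{\ell-2}$ occur. For $v_i\in W$, the last of these contributes exactly $\eta(v_1*\cdots*v_\ell,K_{\ell-2})$ to $\Phi^K(1;v)$.

Let $\Phi$ be any real extension of $\Omega$. By Lemma 6 and (R1), there is a unique successive choice of $K_0,K_1,\dots$ for which $\Phi^K=\Phi$ in genus 0. Theorem 3 then gives $\Phi^K=\Phi$ in all genera. ∎

## 6. Virasoro constraints

### 6.1. The operators

Give $H[z,z^{-1}]$ Givental's symplectic form $\varpi(f,f')=\operatorname{Res}_{z=0}\eta(f(-z),f'(z))\,dz$. The involution $s$ preserves $\varpi$. Its fixed space
$$\mathcal H=\bigoplus_{k\text{ even}}H^-z^k\ \oplus\bigoplus_{k\text{ odd}}H^+z^k$$
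is therefore symplectic. It is polarized by the subspaces $\mathcal H_+$ and $\mathcal H_-$ of nonnegative and negative powers of $z$.

For $\mathbf t\in\mathcal H_+$, the *real descendant potential* is
$$Z=\exp\sum_{\ell\ge1}\Big(\sum_h\frac{\lambda^{2h-2}}{2\,\ell!}\langle\mathbf t^{\otimes\ell}\rangle_h+\sum_g\frac{\lambda^{g-1}}{2^\ell\,\ell!}\langle\mathbf t^{\otimes\ell}\rangle^{\mathbb R}_g\Big).\tag{6.1}$$
It counts possibly disconnected real maps. The first sum is the contribution of doublets.

Put $\hbar=2\lambda^2$ and $\mathbf q=\mathbf t-z\mathbf 1$. Choose homogeneous bases $b_\alpha$ of $\mathcal H_+$ and $b^\alpha$ of $\mathcal H_-$ with $\varpi(b^\alpha,b_\beta)=\delta^\alpha_\beta$. Write $\partial_\alpha$ for the derivative along $b_\alpha$. For a vector $w=w_++w_-$ and an infinitesimally symplectic operator $A$ on $\mathcal H$, set
$$\hat w=\partial_{w_+}+\hbar^{-1}\varpi(\mathbf q,w_-),$$
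$$L_A=\frac1{2\hbar}\varpi(\mathbf q,A\mathbf q)+\sum\varpi(b^\alpha,A\mathbf q)\,\partial_\alpha+\frac\hbar2\sum\varpi(b^\alpha,Ab^\beta)\,\partial_\alpha\partial_\beta.$$
Then $[\hat w,L_A]=\widehat{Aw}$. Consequently
$$e^{\hat w}L_Ae^{-\hat w}=L_A+\widehat{Aw}+\text{const}.\tag{6.2}$$

Let $\mu v=(|v|-\frac n2)v$. Following [Gi], put
$$l_0=z\partial_z+\tfrac12+\mu+\frac{c_1(X)\cup}{z},\qquad l_m=(l_0z)^m\,l_0.$$
The operator $l_0$ commutes with $s$, while $z$ anticommutes with it. So $l_m$ preserves $\mathcal H$ for even $m\ge0$. For such $m$ we define $L_m=L_{l_m|_{\mathcal H}}$.

Up to the constant term of $L_0$, this is the usual Virasoro operator with $\hbar=2\lambda^2$ and with the terms involving variables outside $\mathcal H_+$ deleted.

All potentials below are handled through their logarithms. We write $F\doteq G$ if $\log F-\log G$ is independent of $\mathbf q$. We call $F$ an *eigenfunction* of $L$ if $F^{-1}LF$ is independent of $\mathbf q$.

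**Lemma 7.** *$Z$ is an eigenfunction of $L_0$.*

*Proof.* The operator $L_0$ has no second-order part. For the doublet sum, together with the term $\varpi(\mathbf q,l_0\mathbf q)/2\hbar$, the claim is half of the standard $L_0$ equation of complex GW theory.

For the real sum, the shift $\mathbf q=\mathbf t-z\mathbf 1$ produces the derivative along $-\frac{3-n}2z\mathbf 1-c_1(X)$. A derivative is half an insertion. By (G5), the terms containing $c_1(X)\cup v_i$ cancel. The invariant with insertions $v_i\psi^{k_i}$ is then multiplied by
$$\sum_{i=1}^\ell\Big(k_i+|v_i|+\frac{1-n}2\Big)-\frac{3-n}2(g-1+\ell)-\frac12c_1(B).$$
This is zero by the dimension formula.

For $\ell\ge1$, the only case not covered by (G5) is $(g,\ell,B)=(0,1,0)$. It involves integrals over $X^\phi\times\mathbb R\overline M_{0,2}=X^\phi\times S^1$ of even-degree classes pulled back from the factors. These integrals vanish. ∎

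### 6.2. Input from the complex theory

Let $E=c_1(X)+\sum(1-|T_\alpha|)t^\alpha T_\alpha$ be the Euler field at $t$. It is anti-invariant. Put $U=E*$, and define $S(z)$ by
$$\eta(Sa,b)=\eta(a,b)+\Big\langle\!\Big\langle\frac a{z-\psi},b\Big\rangle\!\Big\rangle_0.$$
The conjugation symmetry of the complex invariants gives $Ss=sS$. Put
$$l_0^t=z\partial_z+\tfrac12+\mu+U/z,\qquad l_0^U=z\partial_z+\tfrac12+U/z,$$
and form $l_m^t$ and $l_m^U$ from these as above. Homogeneity of the complex theory gives [Gi, T]
$$Sl_m=l_m^tS,\qquad l_m^tR=Rl_m^U.\tag{6.3}$$

Givental's quantizations are
$$(\hat RF)(\mathbf q)=(e^{\frac\hbar2\partial_\Pi}F)(R^{-1}\mathbf q),\qquad(\hat S^{-1}F)(\mathbf q)=e^{\langle\!\langle\mathbf q,\mathbf q\rangle\!\rangle_0/2\hbar}F([S\mathbf q]_+).$$
Here $\partial_\Pi$ is the second-order operator given by the projection of $\Pi$ to the $s$-invariant part in each factor.

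For $G=R$ or $S$, conjugation by $\hat G$ sends $\hat w$ to $\widehat{Gw}$, and sends $L_A$ to $L_{GAG^{-1}}$ plus a constant [Gi]. These identities use only the polarized symplectic structure. They hold on $\mathcal H$ because $R$ and $S$ commute with $s$.

### 6.3. The real Givental formula

Let $\mathcal A=\sum\frac{\lambda^{g-1}}{2^\ell\ell!}\Phi_g(1;\mathbf t^{\otimes\ell})$ be the ancestor potential. Here $\Phi_g$ is the genus $g$ part of $\Phi$, and the sum includes disconnected curves and the empty curve.

The map $f\mapsto f+sf$ identifies $W[z,z^{-1}]$ with $\mathcal H\otimes\Bbbk$ and doubles the symplectic form. So quantization on $\mathcal H$ with $\hbar=2\lambda^2$ is quantization on $W[z,z^{-1}]$ with $\hbar=\lambda^2$. Let $\mathcal T$ be the potential of $\Omega^{\rm top}|_W$, with genus weight $\lambda^{2h-2}$. It is a product of $\dim W$ rescaled Witten–Kontsevich functions.

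Let $K$ be the series given by Theorem B, and put
$$\mathsf K=K+sK,\qquad J=\sum_\alpha\Big\langle\!\Big\langle\frac{T_\alpha}{z+\psi}\Big\rangle\!\Big\rangle^{\mathbb R}_0\,T^\alpha.$$

**Proposition 8.** *If $X$ is semisimple, then*
$$\mathcal A\doteq\hat R\,e^{\lambda\hat{\mathsf K}}\,\mathcal T,\qquad Z\doteq e^{\lambda\hat J}\,\hat S^{-1}\mathcal A.\tag{6.4}$$
*In the second identity, $Z$ is expanded at $\mathbf q=t-z\mathbf 1$.*

*Proof.* Write $\mathbf t=f+sf$ with $f\in W[z]$. By (R1), an insertion of $\mathbf t/2$ equals an insertion of $f$. In (5.1) we have $g-1=2h-2+k$. So the potential of $\Psi^K$ is that of $\Upsilon|_W$ evaluated at $f+\lambda K$, up to the factor coming from unmarked curves.

In (5.2), each pair of nodes raises $g$ by 2 and has coefficient $\frac14$. Each extra insertion acts on the potential as twice a derivative. So the nodes act by $\exp(\lambda^2\partial_\Pi)=\exp(\frac\hbar2\partial_\Pi)$. The legs and the translation $T$ combine to give $\mathbf q\mapsto R^{-1}\mathbf q$. This proves the first identity.

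For the second we follow Kontsevich and Manin [KM]. Suppose $g+\ell\ge2$. On the space of real maps with extra pairs carrying $t$, let $\bar\psi_i$ be pulled back from $\mathbb R\overline M_{g,\ell}$. The natural map between the two cotangent lines at $z_i^+$ is locally a product of smoothing parameters. The nodes involved are those cutting off a rational tail whose only retained marked point is $z_i^+$.

Such a node is non-real. Otherwise $\sigma$ would either preserve the tail, which would then contain $z_i^-$, or swap the two sides, which would force $(g,\ell)=(0,1)$. So (G3) and (G4) give
$$\langle\!\langle v\psi^{k+1}\bar\psi^r,\dots\rangle\!\rangle^{\mathbb R}_g=\langle\!\langle v\psi^k\bar\psi^{r+1},\dots\rangle\!\rangle^{\mathbb R}_g+\sum_\alpha\langle\!\langle v\psi^k,T_\alpha\rangle\!\rangle_0\,\langle\!\langle T^\alpha\bar\psi^r,\dots\rangle\!\rangle^{\mathbb R}_g.$$
Iterating, a descendant insertion $f$ equals the ancestor insertion $[Sf]_+$.

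The doublet terms, including the unstable ones, are handled by the complex descendant–ancestor formula [Gi]. The only remaining term is the real term with $(g,\ell)=(0,1)$. Up to a constant it is
$$\frac1{2\lambda}\langle\!\langle\mathbf q\rangle\!\rangle_0^{\mathbb R}=\frac\lambda\hbar\,\varpi(\mathbf q,J)=\lambda\hat J.\qquad∎$$

### 6.4. Proof of Theorem C

**Lemma 9.** *Let $w=\sum_{k\in\mathbb Z}w_kz^k$ be $s$-invariant, with $w_k\in V$. If $\mathcal A$ is an eigenfunction of $\hat w$, then $w=0$.*

*Proof.* The expression $\mathcal A^{-1}\hat w\mathcal A$ is well defined, because the $\psi$ classes are nilpotent on each moduli space of curves. Let $\bar F_0$ be the complex genus 0 ancestor potential. The coefficient of $\lambda^{-2}$ shows that $\partial_{w_+}\bar F_0+\varpi(\mathbf q,w_-)$ is constant.

The function $\bar F_0$ is at least cubic in $\mathbf t$. So the linear terms give $w_-=0$.

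Suppose $w_k$ is the first nonzero coefficient. Take $\mathbf t=a=e-\phi e$ for a primitive idempotent $e$. The terms of degree $k+2$ in $\mathbf t$ give
$$0=\int_{\overline M_{0,k+3}}\Omega_{0,k+3}(w,a,\dots,a)=\eta(w_k,\,e+(-1)^k\phi e)=2\eta(w_k,e).$$
The last step uses $\phi w_k=-(-1)^kw_k$. This holds for every $e$, so $w_k=0$, a contradiction. ∎

On the line of an idempotent with $U$-eigenvalue $u$, we have $l_m^U=z^{-1}(z^2\partial_z+\frac z2+u)^{m+1}$. This is a linear combination of the operators $l_{-1},\dots,l_m$ of a point. By the Witten–Kontsevich theorem [K], $\mathcal T$ is an eigenfunction of $L_{l_m^U}$.

Let $m\geq 0$ be even. Equations (6.2)–(6.4) give two statements:

* $\mathcal A$ is an eigenfunction of $L_{l^t_m}+\lambda\,(l_m^tR\mathsf K)^\wedge$.
* $Z$ is an eigenfunction of $L_m$ if and only if $\mathcal A$ is an eigenfunction of $L_{l^t_m}-\lambda\,(l_m^tSJ)^\wedge$.

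Put $\Xi=SJ+R\mathsf K=\sum_{k\in\mathbb Z}\Xi_kz^k$. The operator $l_m^t$ acts on this two-sided series, since it shifts powers of $z$ by bounded amounts. Subtracting the two operators and applying Lemma 9, we obtain
$$Z\text{ is an eigenfunction of }L_m\iff l_m^t\,\Xi=0.\tag{6.5}$$

Lemma 7 now gives $l_0^t\Xi=0$. Hence $l_m^t\Xi=(l_0^tz)^ml_0^t\Xi=0$. By (6.5), $Z$ is an eigenfunction of $L_m$ for every even $m$. This identity has coefficients in $\Lambda[[t]]$, so we may set $t=0$.

Finally, $[l_0,l_m]=ml_m$ gives $[L_0,L_m]=-mL_m$ plus a constant. The constant is the trace of a finite-rank operator that raises the total degree $|v|+k$ of $vz^k$ by $m$. So it vanishes for $m>0$. Since $Z$ is an eigenfunction of both $L_0$ and $L_m$,
$$0=[L_0,L_m]Z=-mL_mZ.$$
This proves Theorem C. ∎

**The series $K$.** The equation $l_0^t\Xi=0$ also gives
$$\Xi_{-1}=\sum_\alpha\langle\!\langle T_\alpha\rangle\!\rangle_0^{\mathbb R}\,T^\alpha,\qquad E*\Xi_{k+1}=-(\mu+k+\tfrac12)\,\Xi_k,\qquad\mathsf K=R^{-1}\sum_{k\ge0}\Xi_kz^k.\tag{6.6}$$
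The operator $E*$ is invertible over $\Bbbk$. Indeed, its eigenvalues are the canonical coordinates, and the one belonging to $e$ has derivative 1 along the anti-invariant vector $e-\phi e$. So (6.6) determines $K$ from the primary genus 0 invariants.

## 7. Genus one and the proof of Theorem D

Let $X$ be semisimple, and put $\kappa=\mathsf K(0)=\Xi_0$. We evaluate (5.2) on $\mathbb R\overline M_{1,1}$ with $\gamma=1$. There are two contributions.

* The term $e=0$ has $(h,k)=(0,2)$. It gives $\frac12\eta(v*\kappa,\kappa)$.
* The term $e=1$ comes from a doublet of spheres with $z_2^+$ and $z_3^+$ on opposite components. There are two such configurations, and $\Pi(0,0)=(R_1\otimes1)\Delta$. Together they give $-\frac12\sum_\alpha\eta(v*R_1T_\alpha,\phi T^\alpha)$.

Therefore
$$\langle\!\langle v\rangle\!\rangle_1^{\mathbb R}=\tfrac12\eta(v*\kappa,\kappa)+\tfrac12\operatorname{tr}\big(\phi\circ(v*)\circ R_1\big).$$
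By (6.3) we have $[R_1,U]=\mu$. Also $\phi U=-U\phi$. So for $\phi$-invariant $b$,
$$\langle\!\langle E*b\rangle\!\rangle_1^{\mathbb R}=\tfrac12\eta(E*b*\kappa,\kappa)-\tfrac14\operatorname{tr}\big(\phi\circ(b*)\circ\mu\big).\tag{7.1}$$

By (G5), $\langle\!\langle E\rangle\!\rangle_1^{\mathbb R}$ reduces to the degree 0 invariant with the single insertion $c_1(X)$. That invariant is zero, because anti-invariant classes vanish on $X^\phi$. Taking $b=\mathbf 1$ in (7.1) gives
$$\eta(E*\kappa,\kappa)=\tfrac12\operatorname{tr}(\phi\mu).\tag{7.2}$$

*Proof of Theorem D.* Let $T_0,\dots,T_3$ be the powers of the hyperplane class of $\mathbb P^3$. Put $t=xT_1+yT_3$ and $q=Q^2e^x$. Define
$$A=\sum_d\frac{N_d\,q^dy^{2d-1}}{(2d-1)!},\qquad\tilde A=\sum_d\frac{\tilde N_d\,q^dy^{2d-1}}{(2d-1)!},\qquad G=\sum_dN^{\mathbb R}_{1,d}\frac{(Qe^{x/2}y/2)^d}{d!}.$$
Here $E=4T_1-2yT_3$. The definition of the quantum product gives
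$$E*T_1=4T_2+2(\partial_xA)\mathbf 1,\qquad E*T_2=4T_3+2\tilde A\,T_1,$$
$$\operatorname{tr}(\phi\mu)=-2,\qquad\operatorname{tr}\big(\phi\circ(T_2*)\circ\mu\big)=\partial_x\tilde A.$$

By (6.6), $E*\kappa=(\frac12-\mu)\Xi_{-1}$. The vector $\Xi_{-1}$ lies in the span of $\mathbf 1$ and $T_2$, and $\mu T_2=\frac12T_2$. So $E*\kappa=c\mathbf 1$ for a scalar $c$.

Consider the linear form $b\mapsto\eta(E*b*\kappa,\kappa)$. At $b=\mathbf 1$ it equals $-1$, by (7.2). At $b=E*T_1$ it equals $c^2\eta(T_1,\mathbf 1)=0$. Hence at $b=T_2$ it equals $\frac12\partial_xA$.

We also have $\langle\!\langle T_1\rangle\!\rangle_1^{\mathbb R}=2\partial_xG$ and $\langle\!\langle T_3\rangle\!\rangle_1^{\mathbb R}=2\partial_yG=4\partial_xG/y$. So (7.1) with $b=T_2$ reads
$$(16/y+4\tilde A)\,\partial_xG=\tfrac14\,\partial_x(A-\tilde A).$$
Setting $y=1$ gives Theorem D. ∎

For $d=1,\dots,5$, the complex counts are $N_d=1,0,1,4,105$ and $\tilde N_d=1,1,5,58,1265$. Theorem D then gives:

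| $d$ | 2 | 4 | 6 | 8 | 10 |
|---|---|---|---|---|---|
| $N^{\mathbb R}_{1,d}$ | $0$ | $-1$ | $-4$ | $-1000$ | $-65216$ |

The first four values agree with those computed by localization in [NZ, Table 2]. In genus 1 and even degree, the orientation used there coincides with ours.
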